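# Equipartition in the Fermi–Pasta–Ulam–Tsingou Chain with Random Masses Is Slower than Any Power Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Fermi–Pasta–Ulam–Tsingou chain with independent random masses, in the thermodynamic limit at temperature $\lambda^2$. We prove that all but a vanishing fraction of the normal modes keep their energy for times longer than any power of $1/\lambda$. For uniformly convex potentials, we also construct states far from equipartition whose energy spectrum persists over the same times. Hence the inverse-square law predicted for the equipartition time of this chain fails as $\lambda\to0$. The chain is unpinned, so its localization length diverges at low frequency. The masses may have any non-degenerate law with compact support in $(0,\infty)$, including a mixture of two isotopes.

## 1. Introduction

Fermi, Pasta, Ulam and Tsingou (FPUT) observed that a short anharmonic chain shares energy among its normal modes very slowly [12]. The main question since then has been how slow this is in the thermodynamic limit, where the number of particles tends to infinity at a small, fixed energy per particle. Kinetic theory predicts a power law. We show that no power law holds when the masses are random.

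### 1.1 Model

The equations of motion are
$$m_x\ddot q_x=V'(q_{x+1}-q_x)-V'(q_x-q_{x-1}),$$
with i.i.d. masses $m_x$ and, for example, $V(r)=r^2/2+\alpha r^3/3+\beta r^4/4$. We write the temperature as $\lambda^2$.

The modes of the harmonic chain are localized. Since momentum is conserved, however, their frequencies $\nu$ extend down to zero, where the localization length diverges like $\nu^{-2}$ [22, 1, 4]. Every mode therefore overlaps with arbitrarily many long waves.

### 1.2 Earlier Rigorous Results

For equal masses, the energies of packets of modes are almost conserved in the thermodynamic limit up to times close to $\lambda^{-2}$ [21, 16]. For alternating masses, the total energy of the optical branch is conserved up to a power of $1/\lambda$ that depends on the mass ratio [20]. See [2] for a recent survey.

Bounds to all orders are known for disordered chains whose localization length is bounded, see for instance [25]. The result closest to ours is that of De Roeck, Huveneers and Prośniak [11], who prove that mode energies are conserved to all orders in the pinned Klein–Gordon chain at fixed coupling. Their proof uses a spectral gap and a smooth distribution of the disorder, and it removes resonances by shifting all the pinning constants together. Here there is no gap, the law may have atoms, and rescaling all the masses leaves every resonance intact.

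### 1.3 Kinetic Predictions and Numerics

Using wave turbulence theory and simulations, Wang, Fu, Zhang and Zhao [26] concluded that the equipartition time of the mass-disordered chain obeys
$$T_{\rm eq}\propto g^{-2}\tag{1.1}$$
in the thermodynamic limit, for arbitrarily weak nonlinearity $g$. Here $g=\lambda$ for a cubic term and $g=\lambda^2$ for a quartic one. The recent review [14] lists this chain among the systems that follow (1.1), and separates it from the fully localized systems, for which higher exponents are observed.

On the other hand, Banerjee and Altman [3] argued, in a model of electron hopping, that the long waves of a disordered chain form a poor bath because their local spectrum is discrete.

### 1.4 Asymptotic Localization Without Pinning

We prove that the relaxation time exceeds $\lambda^{-n}$ for every $n$. Thus (1.1) can describe at most an intermediate regime.

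The first difficulty is to bound the denominators $\sigma_1\nu_1+\dots+\sigma_d\nu_d$ from below without a continuous random parameter. Such denominators also arise for the nonlinear Anderson model [13]. Decorrelation of two eigenvalues was studied in [18] for smooth disorder, and level spacings were studied in [7, 17] for singular disorder. We need any number of distant eigenvalues. We reveal the masses one by one in the tails of the modes. Each eigenvalue responds through a Möbius function of the transfer matrices, and an algebraic argument shows that these responses do not cancel.

The second difficulty is the unbounded number of long waves. Among $d$ frequencies, one can always find an empty range of scales. We arrange the scales so that the frequencies below this range are too small to compensate the mismatch of those above it.

### 1.5 Organization of the Paper

Section 2 states the results. Section 3 deduces the dynamical theorems from the existence of approximate integrals of motion, Proposition 1. Section 4 constructs these integrals under a non-resonance statement, Proposition 2. Section 5 bounds the denominators, and Section 6 proves both propositions. Appendix A contains the localization estimates.

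## 2. Model and Results

### 2.1 Model

Let $(m_x)_{x\in\mathbb Z}$ be i.i.d., not almost surely constant, with values in $[m_-,m_+]\subset(0,\infty)$. We write $\mathsf P$ and $\mathsf E$ for their law and expectation. Let $V(r)=r^2/2+\sum_{j\ge3}v_jr^j$ be a polynomial with $V(r)>0$ for $r\ne0$.

We take free ends, set $r_x=q_{x+1}-q_x$, and rescale all variables by $\lambda$. The Hamiltonian becomes
$$H=\sum_{x=1}^N\frac{p_x^2}{2m_x}+\sum_{x=1}^{N-1}V_\lambda(r_x)=\sum_{j\ge0}\lambda^jH_j,\qquad V_\lambda(r)=\lambda^{-2}V(\lambda r).$$
We use the coordinates $z_x=p_x/\sqrt{m_x}$ and $z_{x+1/2}=r_x$. Then $H_0=|z|^2/2$, and $H_j=v_{j+2}\sum_xr_x^{j+2}$ for $j\ge1$. The Poisson bracket is normalized by $\dot f=\{f,H\}$. The brackets $\{z_y,z_{y'}\}$ are bounded numbers that vanish unless $|y-y'|=1/2$.

The Gibbs state $\langle\cdot\rangle$ has density proportional to $e^{-H}$ and is invariant. Under it the $z_y$ are independent, with moments bounded uniformly in $\lambda\le1$. Since $\langle V_\lambda'(r_x)\rangle=0$, we have $\langle z_y\rangle=O(\lambda)$.

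### 2.2 Harmonic Chain

We give the definitions for $[1,L]$. They extend to any interval by translation. A *mode* is a real solution of
$$-\Delta\psi=Em\psi,\qquad \psi_0=\psi_1,\quad\psi_{L+1}=\psi_L,\qquad \|\psi\|^2:=\sum_{x=1}^Lm_x\psi_x^2=1,$$
where $\Delta$ is the lattice Laplacian. The eigenvalues $E=\nu^2$ are simple and lie in $[0,E_+]$, with $E_+=4/m_-$. We label the frequencies $0=\nu_0<\nu_1<\dots<\nu_{L-1}$. For $k\ge1$, set
$$\varphi_k(x)=\sqrt{\frac{m_x}2}\,\psi_k(x),\qquad \varphi_k(x+\tfrac12)=\frac{\mathrm i\,(\psi_k(x+1)-\psi_k(x))}{\sqrt2\,\nu_k}.$$
Let $\varphi_0(x)=\sqrt{m_x}\psi_0(x)$ and $\varphi_0(x+\frac12)=0$, where $\psi_0(\cdot)$ is the constant mode. The vectors $\varphi_0,\varphi_k,\bar\varphi_k$ form an orthonormal basis.

The *amplitudes* are $a_k^+=\varphi_k\cdot z$, $a_k^-=\bar\varphi_k\cdot z$ and $a_0=\varphi_0\cdot z$, where the dot product is bilinear. The energy of mode $k\ge1$ is $\mathcal E_k=a_k^+a_k^-$. We have
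$$H_0=\tfrac12a_0^2+\sum_{k\ge1}\mathcal E_k,\qquad \{a_k^\pm,\mathcal E_l\}=\pm\mathrm i\nu_k\delta_{kl}\,a_k^\pm,$$
and $a_0$ commutes with every function of $z$.

The vectors $\Psi_x=(\psi_{x+1},\psi_x)$, $0\le x\le L$, satisfy $\Psi_x=T_x\Psi_{x-1}$, where
$$T_x=T(E,m_x),\qquad T(E,m)=\begin{pmatrix}2-Em&-1\\1&0\end{pmatrix}.$$
We call the interval *localized* if every mode with $E\ge1/L$ has a center $\mathbf x$ such that
$$|\Psi_{y'}|\le L^A(1+c_0E)^{-|y'-y|}\,|\Psi_y|\quad\text{whenever }\mathbf x\le y\le y'\text{ or }y'\le y\le\mathbf x.\tag{2.1}$$
The constants $A$ and $c_0$ are fixed in Appendix A.

### 2.3 Constants

The letters $C,c$ denote positive deterministic constants that may change from line to line. They may depend on the law of the masses, on $V$, and on the parameters $n,d,\kappa$ below. They do not depend on $\lambda$ or on the length of any interval. Throughout, $\lambda$ is small enough and $L$ is large enough.

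### 2.4 Main Results

For $w\in[-1,1]^{N-1}$, let $\Phi_w=\sum_kw_k\mathcal E_k$. This includes the energy of any packet of modes.

**Theorem 1.** *For every $n\ge1$ there are constants $\gamma,\lambda_0,C$ such that, almost surely, for all $0<\lambda\le\lambda_0$,*
$$\limsup_{N\to\infty}\ \sup_{|t|\le\lambda^{-n}}\ \sup_w\ \frac1N\Big\langle\big(\Phi_w(t)-\Phi_w(0)\big)^2\Big\rangle\le C\delta,\qquad \delta:=e^{-|\log\lambda|^\gamma}.$$

The variance of $\Phi_w$ is $\sum_kw_k^2+O(\lambda N)$. So the normalized autocorrelation of every macroscopic packet stays close to $1$ up to time $\lambda^{-n}$. Averaging over independent signs $w_k=\pm1$ gives the same bound for $N^{-1}\sum_k\langle(\mathcal E_k(t)-\mathcal E_k(0))^2\rangle$.

The main input concerns the harmonic chain alone. Call a mode of $[1,L]$ *admissible* if $\nu\ge L^{-1/4}$ and $\sum_{x\le4L/5}m_x\psi_x^2\ge1/2$.

**Theorem 2.** *For every $d\ge1$ there is a constant $C_d$ such that the following holds with probability at least $1-C_dL^{-3}$. For every non-empty set $\mathcal J$ of at most $d$ admissible modes of $[1,L]$, and all integers $\sigma_j$ with $0<|\sigma_j|\le d$,*
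$$\Big|\sum_{j\in\mathcal J}\sigma_j\nu_j\Big|\ge\eta(L):=e^{-C_d\log^2L}.$$

### 2.5 Out-of-Equilibrium Dynamics

**Theorem 3.** *Assume that $\inf V''>0$, and let $n\ge1$ and $0<\kappa<1$. There are constants $\gamma,\lambda_0,C$ such that the following holds almost surely, for all $0<\lambda\le\lambda_0$ and all sufficiently large $N$. For any $\theta\in[\kappa,1]^{N-1}$, there is a probability measure $\langle\cdot\rangle_\theta$ on initial data, with a smooth positive density, such that*
$$\sup_{|t|\le\lambda^{-n}}\frac1N\sum_{k=1}^{N-1}\big|\langle\mathcal E_k(t)\rangle_\theta-\theta_k\big|\le Ce^{-|\log\lambda|^\gamma}.$$

For example, take $\theta_k=1$ on the lowest tenth of the modes and $\theta_k=\kappa\ll1$ on the others. Almost all the energy then stays in that tenth. The measure is the generalized Gibbs state (3.4). We do not treat the exact random-phase data used in simulations.

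Theorems 1 and 3 allow a vanishing fraction of exceptional modes, which includes the longest waves. In particular, they give no bound on the thermal conductivity.

## 3. Proof of Theorems 1 and 3

Set $\rho=\exp(|\log\lambda|^{1/2})$. Every fixed power of $\rho$ is $\lambda^{-o(1)}$, and $\lambda\rho^C\le\delta$.

**Proposition 1.** *For every $n\ge1$ there is $\gamma\in(0,1/2)$ such that the following holds almost surely, for all small $\lambda$ and all sufficiently large $N$. There is a set $\mathcal K\subset\{1,\dots,N-1\}$ with $|\mathcal K|\ge(1-C\delta)N$. For each $k\in\mathcal K$ there are a site $x_k$, a vector $\hat\varphi_k$, and real polynomials $u_k,g_k$ such that*
$$|\varphi_k(y)-\hat\varphi_k(y)|\le\lambda(1+|y-x_k|)^{-2},\tag{3.1}$$
$$\{\hat{\mathcal E}_k+\lambda u_k,H\}=\lambda^{n+1}g_k,\qquad \hat{\mathcal E}_k:=|\hat\varphi_k\cdot z|^2.\tag{3.2}$$
*The vector $\hat\varphi_k$ and the polynomials involve only coordinates with $|y-x_k|\le\rho$. The polynomials have degree at most $C$ and coefficients bounded by $\rho$.*

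By (3.1), $\varphi_k$ has at least half of its squared norm within distance $\rho$ of $x_k$. Since $\sum_k|\varphi_k(y)|^2\le1$, at most $C\rho$ indices share the same $x_k$. By Schur's test, the matrix with rows $\varphi_k-\hat\varphi_k$ has norm at most $C\lambda\rho^{1/2}$. Therefore
$$\sum_{k\in\mathcal K}|\mathcal E_k-\hat{\mathcal E}_k|\le\lambda\rho^C|z|^2.\tag{3.3}$$

### 3.1 Proof of Theorem 1

Let $\tilde\Phi=\sum_{k\in\mathcal K}w_k(\hat{\mathcal E}_k+\lambda u_k)$. As in [21, 11], invariance of the Gibbs state reduces the problem to static estimates:
$$\big\langle(\Phi_w(t)-\Phi_w(0))^2\big\rangle\le8\operatorname{Var}(\Phi_w-\tilde\Phi)+2t^2\big\langle\{\tilde\Phi,H\}^2\big\rangle.$$
Each $g_k$ has mean zero by (3.2), and is independent of all but $C\rho^2$ of the others. So the last term is at most $t^2\lambda^{2n+2}\rho^CN$. Similarly, $\operatorname{Var}(\lambda\sum_kw_ku_k)\le\lambda^2\rho^CN$.

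What remains of $\Phi_w-\tilde\Phi$ is a quadratic form $z\cdot Bz$, with $B$ real and symmetric. The modes outside $\mathcal K$ contribute a matrix of norm at most $1$ and rank at most $C\delta N$. By (3.3), the others contribute a matrix of norm at most $\lambda\rho^C$. Independence of the coordinates gives
$$\operatorname{Var}(z\cdot Bz)\le C\big(\operatorname{tr}B^2+|B\langle z\rangle|^2\big)\le C\delta N.\qquad\square$$

### 3.2 Proof of Theorem 3

We use Proposition 1 with $3n+7$ in place of $n$. Partition $[1,N]$ into blocks with lengths between $\ell=\lceil\lambda^{-2n-5}\rceil$ and $2\ell$. Remove from $\mathcal K$ those $k$ for which $x_k$ is within $\lambda\ell$ of an end of its block. This removes at most $C\lambda\rho N$ indices.

Fix a smooth $\zeta:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $\langle\cdot\rangle_\theta$ have density proportional to $e^{-\mathcal H}$, where
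$$\mathcal H=H+\sum_{k\in\mathcal K}w_k(\hat{\mathcal E}_k+\lambda u_k\zeta_k),\qquad w_k=\frac1{\theta_k}-1,\qquad \zeta_k=\zeta\Big(\rho^{-4}\!\!\sum_{|y-x_k|\le\rho}\!\!z_y^2\Big).\tag{3.4}$$
This measure is a product over the blocks and the bonds between them.

*Static estimates.* Write $\sum_kw_k\hat{\mathcal E}_k=z\cdot Bz$. Then $0\le B\le C$, and $B$ has bandwidth at most $2\rho$. The Hessian of $\lambda\sum_kw_ku_k\zeta_k$ has norm at most $\lambda\rho^C$, so $\operatorname{Hess}\mathcal H\ge c$. By Gaussian concentration for uniformly log-concave measures [19], the variable $v\cdot(z-\langle z\rangle_\theta)$ exceeds $s$ with probability at most $e^{-cs^2}$, for every real unit vector $v$.

To bound the mean, write $\nabla\mathcal H=(1+2B)z+\mathsf e$, where $|\mathsf e_y|\le\lambda\rho^C(1+|z_y|)^C$. Expand $(1+2B)^{-1}$ in powers of $1-(1+2B)/C$. The $j$-th power has norm at most $e^{-cj}$ and bandwidth at most $2j\rho$. Hence $(1+2B)^{-1}$ has norm at most $C\rho$ on $\ell^\infty$.

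Since $\langle\nabla\mathcal H\rangle_\theta=0$, the bound $\max_y|\langle z_y\rangle_\theta|\le1$ implies
$$\max_y|\langle z_y\rangle_\theta|\le\lambda\rho^C.\tag{3.5}$$
Now (3.5) holds when $w=0$. By continuity along the segment from $0$ to $w$, it holds for $w$. In particular, every moment of $z_y$ is bounded.

Integration by parts gives $\langle(\overline{\hat\varphi_k}\cdot z)(\hat\varphi_k\cdot\nabla\mathcal H)\rangle_\theta=|\hat\varphi_k|^2=1+O(\lambda)$. By (3.1) and (3.3), the vector $(1+2B)\hat\varphi_k-(1+w_k)\hat\varphi_k$ has norm at most $\lambda\rho^C$, and it has at most $C\rho$ non-zero entries. We obtain
$$|\langle\hat{\mathcal E}_k\rangle_\theta-\theta_k|\le\lambda\rho^C\quad(k\in\mathcal K),\qquad \langle H_0\rangle_\theta\le\sum_k\theta_k+C\delta N.\tag{3.6}$$
The second bound also uses (3.3), (3.5), and the bounded variance of each of the $O(\delta N)$ remaining amplitudes.

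*An isolated block.* Fix a block $J$, with marginal $\mu_J$, and let $z^J(t)$ be its evolution as an isolated chain. The event $\zeta_k\neq1$ has probability at most $C\rho e^{-c\rho^3}$, which is smaller than any power of $\lambda$. The flow preserves Lebesgue measure. So by (3.2), for $|t|\le\lambda^{-n}$, the law of $z^J(t)$ differs from $\mu_J$ in total variation by at most
$$|t|\,\ell\rho^C\lambda^{3n+8}\le\lambda^2.\tag{3.7}$$

*Comparison with the full chain.* We use a propagation estimate of a familiar type, cf. [8]. Let $e_y=p_y^2/2m_y+V_\lambda(r_y)$, with no potential term for $y=N$. Then $\dot e_y=j_y-j_{y-1}$, where $j_y=V_\lambda'(r_y)p_{y+1}/m_{y+1}$ and $j_0=j_N=0$. We also have $|V_\lambda'|+|V_\lambda''|\le C(1+V_\lambda)$.

Pick $x\in J$ and set
$$W_s=s^{-2}\sum_y\zeta\Big(\frac{y-x}s\Big)(1+e_y),\qquad W=W_{2\ell}+W_{4\ell}+W_{8\ell}+\cdots.$$
Summation by parts gives $|\dot W_s|\le CW_{4s}^{3/2}$, so $|\dot W|\le CW^{3/2}$. Since $\langle W\rangle_\theta\le C/\ell$, the event $W(0)\le\lambda^{-2}/\ell$ has probability at least $1-C\lambda^2$.

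On this event, $W(t)\le2\lambda^{-2}/\ell$ for $|t|\le\lambda^{-n}$. The energy in $J$ is then at most $CK^2$ for both evolutions, where $K=\sqrt\ell/\lambda$. Put $D_y=|p_y-p_y^J|+K|r_y-r_y^J|$. We have $D_y\le CK^2$ and, away from the ends of $J$,
$$D_y(t)\le CK\,\Big|\int_0^t(D_{y-1}+D_y+D_{y+1})\Big|.$$
After $j=\lfloor\lambda\ell/3\rfloor$ iterations we find $D_y(t)\le CK^2(CK|t|)^j/j!\le e^{-c\lambda\ell}$, at distance at least $\lambda\ell/2$ from the ends.

Let $f\ge0$ be a polynomial in the coordinates of this inner region. Assume that it has bounded degree, and that its coefficients and its number of variables are at most $\rho^C$. Discard the complement of the above event, which is allowed because $f\ge0$. Then (3.7) and the Cauchy–Schwarz inequality under $\mu_J$ give
$$\langle f(t)\rangle_\theta\ge\langle f\rangle_\theta-\lambda\rho^C.\tag{3.8}$$

*Conclusion.* For a large constant $C_1$, the function $C_1H-H_0$ is a sum of non-negative polynomials in one coordinate each. The bound (3.8) applies to all but $C\lambda N$ of them. Since $H$ is conserved,
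$$\sum_k\langle\mathcal E_k(t)\rangle_\theta\le\langle H_0(t)\rangle_\theta\le\langle H_0\rangle_\theta+\lambda\rho^CN\le\sum_k\theta_k+C\delta N.$$
Applying (3.8) to $\hat{\mathcal E}_k$, and using (3.3) and (3.6), gives $\sum_k(\theta_k-\langle\mathcal E_k(t)\rangle_\theta)_+\le C\delta N$. These two bounds prove the theorem. $\square$

## 4. Approximate Integrals of Motion

Fix $n$, and set
$$d=n+2,\qquad R_0=\lceil\delta^{-4}\rceil,\qquad \varepsilon=e^{-\log^2\lambda}.$$
The exponent $\gamma$ in $\delta$ is chosen at the end of this section. It affects how small $\lambda$ must be, but not the other constants. A quantity is *negligible* if it is at most $\lambda^{-C}\varepsilon$. For example, $e^{-c\sqrt{R_0}}$ is negligible.

### 4.1 Tagged Modes

Let $\Lambda_\ell=[x-\ell,x+\ell]$. We call $x\in\mathbb Z$ *good* if, for every integer $\ell\ge R_0$, the interval $\Lambda_\ell$ is localized and satisfies the conclusion of Theorem 2. In this section we fix a good site $x$ and work with the chain on $\Lambda=\Lambda_{\lceil1/\lambda\rceil}$.

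A mode of $\Lambda$ is *tagged* if $\nu\ge R_0^{-1/4}$ and $|\psi_x|\ge\lambda$. Fix one, with vector $\varphi$, amplitudes $a^\pm$ and energy $\mathcal E$. Let $\hat\varphi$ be the restriction of $\varphi$ to $|y-x|\le R_0$.

Each monomial in the amplitudes is an eigenvector of $\mathcal L=\{\cdot,H_0\}$, with eigenvalue $\mathrm i\omega$. We call $\omega$ its *frequency*. Its *charge* is its degree in $a^+$ minus its degree in $a^-$. A mode $k\ge0$ is *$R$-visible* if $|\varphi_k(y)|\ge\varepsilon$ for some $y$ with $|y-x|\le R$.

**Proposition 2.** *The vector $\varphi-\hat\varphi$ is negligible. Moreover, for each integer $R\ge R_0$ there is a deterministic integer $R^\sharp\ge R$, with $\log R^\sharp\le(\log R)^C$, such that the following holds if $R^\sharp\le1/\lambda$. Every monomial of degree at most $d$ and non-zero charge that involves only $R$-visible modes has $|\omega|\ge1/R^\sharp$.*

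### 4.2 Local Polynomials

All polynomials below have bounded degree. We use the norm
$$\Big\|\sum_\alpha f_\alpha z^\alpha\Big\|^2=\sum_\alpha\alpha!\,|f_\alpha|^2.$$
It is invariant under unitary substitutions, so the monomials in the amplitudes are orthogonal. There are $O(1/\lambda)$ variables. Hence a product or bracket of a negligible polynomial with a polynomial of norm at most $\lambda^{-C}$ is negligible.

For $R_0\le R\le1/\lambda$, we call $f$ *$R$-local* if $f=f'+f''$, where $f''$ is negligible, $\|f'\|\le R$, and $f'$ involves only coordinates with $|y-x|\le R$.

Let $\Pi$ be the projection on the monomials of zero charge, so that $\{\mathcal E,\Pi f\}=0$. It is the average over $\phi\in[0,2\pi]$ of the substitutions
$$z\mapsto z+(e^{\mathrm i\phi}-1)(\varphi\cdot z)\bar\varphi+(e^{-\mathrm i\phi}-1)(\bar\varphi\cdot z)\varphi.$$
Replacing $\varphi$ by $\hat\varphi$ here causes a negligible error. After this replacement, only coordinates with $|y-x|\le R_0$ are affected. Consequently, if $f,g$ are $R$-local, then
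$$f+g,\quad\{f,g\},\quad\{f,H_j\},\quad\Pi f,\quad(1-\Pi)H_j\qquad\text{are }R^C\text{-local}.\tag{4.1}$$

**Lemma 1.** *Let $f$ be real, homogeneous of degree at most $d$, and $R$-local, with $\Pi f=0$. Assume that $(R^\sharp)^5\le1/\lambda$. There is a real, homogeneous, $(R^\sharp)^5$-local polynomial $\chi$ of the same degree such that $f-\mathcal L\chi$ is negligible.*

*Proof.* Expand $f$ in the amplitudes. Monomials of zero charge are absent, and those containing a mode that is not $R$-visible have negligible coefficients. By Proposition 2, all the others satisfy $1/R^\sharp\le|\omega|\le\Omega:=d\sqrt{E_+}$.

Let $M=(R^\sharp)^3$ and define a polynomial $Q$ by
$$1-sQ(s)=(1+s^2/\Omega^2)^M.$$
Set $\chi=Q(\mathcal L)f$. The map $f\mapsto f-\mathcal L\chi$ multiplies each monomial by $(1-\omega^2/\Omega^2)^M\in[0,1]$. For $|\omega|\ge1/R^\sharp$, this factor is at most $e^{-R^\sharp/\Omega^2}$. So $f-\mathcal L\chi$ is negligible.

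Finally, $|Q(\mathrm i\omega)|\le CM$ for $|\omega|\le\Omega$, the degree of $Q$ is less than $2M$, and $\mathcal L$ enlarges supports by at most $1/2$. This gives the locality of $\chi$. $\square$

### 4.3 The Expansion

We apply Lie transforms that remove the dependence on the phase of the tagged mode. We work with formal series in $s$ modulo $s^{n+1}$, and write $\operatorname{ad}\chi=\{\chi,\cdot\}$. Let $\mathsf H^{(0)}=\sum_is^iH_i$.

For $j=1,\dots,n$, let $h_j$ be the coefficient of $s^j$ in $\mathsf H^{(j-1)}$. Let $\chi_j$ be given by Lemma 1 for $f=(1-\Pi)h_j$, and set
$$\mathsf H^{(j)}=e^{-s^j\operatorname{ad}\chi_j}\,\mathsf H^{(j-1)}.$$
By induction and (4.1), the coefficient of $s^i$ is homogeneous of degree $i+2$ and differs from $H_i$ by a local polynomial. Thus $f$ is local at each step.

Each step replaces $\log R$ by at most $(\log R)^C$, and there are $n$ steps. Since $\log R_0\le5|\log\lambda|^\gamma$, we can fix $\gamma$ so small that all scales stay below $\bar R=\exp(|\log\lambda|^{1/3})$. In particular, Lemma 1 always applies.

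Step $j$ leaves the lower coefficients unchanged. It replaces $h_j$ by $h_j-\mathcal L\chi_j$, which equals $\Pi h_j$ up to a negligible error. Hence $\{\mathcal E,\mathsf H^{(n)}\}$ has negligible coefficients. Lie transforms preserve brackets, so the same holds for $\{\mathsf F,\mathsf H^{(0)}\}$, where
$$\mathsf F=e^{s\operatorname{ad}\chi_1}\cdots e^{s^n\operatorname{ad}\chi_n}\mathcal E=\sum_{j=0}^ns^jF_j.$$
The $F_j$ are $\bar R$-local. Drop their negligible parts, replacing $F_0$ by $|\hat\varphi\cdot z|^2$, and put $s=\lambda$. We obtain
$$\{|\hat\varphi\cdot z|^2+\lambda u,H\}=\lambda^{n+1}g,\tag{4.2}$$
where the negligible terms have been absorbed in $g$. The real polynomials $u,g$ have bounded degree and coefficients at most $\bar R^C\le\rho$. They involve only coordinates with $|y-x|\le\rho$. Therefore (4.2) holds in every chain that contains $\Lambda$.

## 5. Bound on Denominators

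In this section we prove Theorem 2. The interval is $[1,L]$, and a *configuration* is any $m\in[m_-,m_+]^L$. We write $X=O^*(Y)$ if $|X|\le L^CY$.

### 5.1 Preliminaries on Localization

The following facts are proved in Appendix A.

**Proposition 3.** *For suitable constants $A,c_0$ in (2.1), and a constant $A_1\ge1$, the following hold.*

*(a) The interval is localized with probability at least $1-CL^{-3}$.*

*(b) Let $v_0\ne0$ and $v_j=M_jv_{j-1}$ for $1\le j\le k\le L$, where each $M_j$ has the form $T(E,m)^{\pm1}$. Assume that $|v_i|\le D|v_j|$ for all $i\le j$. Then*
$$\|M_j\cdots M_{i+1}\|\le CLD^2|v_j|/|v_i|.$$
*If $E$ is replaced by $E'$ and $v_0$ is kept, the new vectors satisfy*
$$|v_j'-v_j|\le CL^2D^2|E'-E|\,|v_j|,$$
*provided that $L^2D^2|E'-E|\le c$. Here $E,E'\in[0,E_+]$.*

*(c) In a localized interval, every eigenvalue $E\ge1/L$ is at distance at least $L^{-A_1}$ from the other eigenvalues.*

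*(d) In a localized interval, suppose that $E\ge2/L$ and that $|\,\|\phi\|-1|+\|(\Delta+Em)\phi\|\le\tau\le L^{-A_1-2}$. Then some mode $(E',\psi')$ satisfies $|E'-E|+\|\psi'-\phi\|=O^*(\tau)$.*

### 5.2 Transfer Matrices at Several Energies

Given $E_1,\dots,E_d$, let $\mathbf M(m)=\bigotimes_{j=1}^dT(E_j,m)^{-1}$. Set $q=4^d$.

**Lemma 2.** *There is a constant $p_0>0$ with the following property. Let $E_1,\dots,E_d\in[L^{-A_1},E_+]$ be at mutual distances at least $L^{-A_1}$. For every $Z\in(\mathbb R^2)^{\otimes d}$ and every linear form $\xi$,*
$$\mathsf P\Big(\big|\xi\big(\mathbf M(m_1)\cdots\mathbf M(m_q)Z\big)\big|\ge L^{-C}|\xi||Z|\Big)\ge p_0.$$

*Proof.* Fix $m'\ne m''$ in the support of the law, and let $h=m''-m'$. Then
$$T(E,m')T(E,m'')^{-1}=\begin{pmatrix}1&hE\\0&1\end{pmatrix},\qquad T(E,m')^{-1}T(E,m'')=\begin{pmatrix}1&0\\hE&1\end{pmatrix}.\tag{5.1}$$
With $P=\mathbf M(m')$ and $Q=\mathbf M(m'')$, this gives $P^{-1}Q=e^{hX}$ and $PQ^{-1}=e^{hY}$. Here $X=\sum_jE_je_j$ and $Y=\sum_jE_jf_j$, where $e_j,f_j$ are the upper and lower nilpotent matrix units acting on the $j$-th factor.

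Assume first only that the $E_j$ are positive and distinct. Since $X,Y$ are nilpotent, they belong to the unital algebra generated by $e^{hX}$ and $e^{hY}$. Taking $k$ commutators of $[X,Y]$ with $X$ produces $\sum_j(2E_j^2)^kE_je_j$. By the Vandermonde determinant, the algebra contains each $e_j$, and similarly each $f_j$. It is therefore the full matrix algebra.

To pass to words of a fixed length, we count dimensions as in [24]. Let $\mathcal S_k$ be the span of the products of $k$ factors equal to $P$ or $Q$. Then
$$\mathcal S_{k+1}=P\mathcal S_k+Q\mathcal S_k=\mathcal S_kP+\mathcal S_kQ.$$
The dimensions are non-decreasing, so $\mathcal S_{k+1}=P\mathcal S_k=Q\mathcal S_k$ for some $k<q$. Left multiplication by $PQ^{-1}$ preserves $\mathcal S_{k+1}$. Left multiplication by $P^{-1}Q$ preserves $\mathcal S_k$, and hence $\mathcal S_{k+1}$ as well. So $\mathcal S_{k+1}$ is a left ideal containing an invertible matrix. It follows that $\mathcal S_{k+1}$, and then $\mathcal S_q$, is the full algebra.

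Consider the function
$$g(E_1,\dots,E_d)=\min_{|\xi|=|Z|=1}\ \max_W|\xi(WZ)|,$$
where $W$ runs over the words of length $q$ in $P,Q$. It is continuous and semialgebraic on $[0,E_+]^d$. We have shown that it vanishes only where $\mathcal D=\prod_jE_j\prod_{i<j}(E_i-E_j)$ does. The Łojasiewicz inequality [5, Cor. 2.6.7] then gives $g\ge c|\mathcal D|^C$. Under our assumptions, $g\ge L^{-C}$.

Finally, $f=\xi(\mathbf M(m_1)\cdots\mathbf M(m_q)Z)$ is a polynomial of bounded degree in $m_1,\dots,m_q$. The restrictions of such polynomials to the support of the law form a fixed finite-dimensional space. On this space the $L^2$ norm and the supremum norm are equivalent. Hence $|f|\ge c\sup|f|$ with probability at least a constant $p_0$. $\square$

### 5.3 Response to Distant Masses

Let $\bar m$ be a localized configuration, and let $(\bar E,\bar\psi)$ be one of its modes, with $\bar E\ge L^{-1/2}$. Fix $s<L$ and set $\tau=\|\bar\psi1_{[s,L]}\|>0$. For any configuration $m$, let
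$$Z(m)=T(\bar E,m_{s+1})^{-1}\cdots T(\bar E,m_L)^{-1}\binom11 .$$

**Lemma 3.** *There is a constant $A_2$ such that the following holds if $\tau\le L^{-A_2}$. There are linear forms $\alpha,\beta$ on $\mathbb R^2$ with $|\det(\alpha,\beta)|=1$ and $|\beta|=O^*(1/\tau)$, such that every localized $m$ that agrees with $\bar m$ on $[1,s]$ has an eigenvalue $E$ with*
$$E-\bar E=O^*(\tau^2),\qquad E-\bar E=\frac{\alpha(Z(m))}{\beta(Z(m))}+O^*(\tau^3).$$

*Proof.* Apply Proposition 3(d) to $\bar\psi$ in the configuration $m$. This gives a mode $(E,\psi)$ with $\|\psi-\bar\psi\|=O^*(\tau)$. In particular, $|\Psi_s|=O^*(\tau)$.

Set $\alpha(v)=\det(\bar\Psi_s,v)$. Green's identity on $[1,s]$ reads
$$(E-\bar E)\sum_{x\le s}m_x\psi_x\bar\psi_x=\alpha(\Psi_s).$$
The sum is $1+O^*(\tau)$, so
$$E-\bar E=\alpha(\Psi_s)+O^*(\tau^3)=O^*(\tau^2).\tag{5.2}$$

Let $y$ maximize $|\bar\Psi_y|$. Then $y<s$, and both $|\bar\Psi_y|$ and $|\Psi_y|$ are at least $cL^{-1/2}$. Both modes satisfy
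$$|\Psi_{x'}|=O^*(|\Psi_x|)\qquad\text{for }y\le x\le x'.\tag{5.3}$$
Indeed, if $x$ is at or to the right of the center, this follows from (2.1). Otherwise $x$ lies between $y$ and the center, and (2.1) gives $|\Psi_x|\ge L^{-C}$.

Let $M=T(\bar E,\bar m_{y+1})^{-1}\cdots T(\bar E,\bar m_s)^{-1}$, and define
$$\beta(v)=\bar\Psi_y\cdot Mv\,/\,|\bar\Psi_y|^2.$$
Since $\beta(\bar\Psi_s)=1$, we have $|\det(\alpha,\beta)|=1$. By (5.3) and Proposition 3(b), $|\beta|=O^*(1/|\bar\Psi_s|)$. By (5.3) again, $\tau=O^*(|\bar\Psi_s|)$. So $|\beta|=O^*(1/\tau)$.

Now apply Proposition 3(b) to $\Psi_L,\Psi_{L-1},\dots,\Psi_y$, replacing $E$ by $\bar E$. The new vectors satisfy $|\Psi_x'-\Psi_x|=O^*(\tau^2|\Psi_x|)$. The vector $\Psi_s'$ is a multiple of $Z(m)$, and $M\Psi_s'=\Psi_y'$. Therefore
$$\beta(\Psi_s')=1+O^*(\tau),\qquad\alpha(\Psi_s')=\alpha(\Psi_s)+O^*(\tau^4).$$
Taking the quotient and using (5.2) proves the lemma. $\square$

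Next take $d$ distinct modes of $\bar m$ with $\bar E_j\ge L^{-1/2}$, and bounded non-zero integers $\sigma_j$. Let $s\le L-q$, and now let $\tau=\max_j\|\bar\psi_j1_{[s,L]}\|$. For $m$ as in Lemma 3, put $F(m)=\sum_j\sigma_j\sqrt{E_j}$, with $E_j$ the eigenvalues provided by that lemma. Then
$$F(m)-F(\bar m)=O^*(\tau^2).\tag{5.4}$$

**Lemma 4.** *There is a constant $A_3\ge A_2$ such that the following holds if $\tau\le L^{-A_3}$. Let $m$ agree with $\bar m$ on $[1,s]$, and sample its other masses from $\mathsf P$. With probability at least $p_0$, either $m$ is not localized or $|F(m)|\ge L^{-C}\tau^2$.*

*Proof.* Let $c_j=\sigma_j/(2\sqrt{\bar E_j})$, so that $|c_j|\ge c$. For localized $m$, Lemma 3 gives
$$F(m)=\frac{\xi(Z_1\otimes\dots\otimes Z_d)}{\prod_i\beta_i(Z_i)}+O^*(\tau^3),$$
where
$$\xi=F(\bar m)\,\beta_1\otimes\dots\otimes\beta_d+\sum_jc_j\,\beta_1\otimes\dots\otimes\alpha_j\otimes\dots\otimes\beta_d.$$
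Let $j$ attain the maximum in $\tau$. Evaluate $\xi$ on a tensor product of unit vectors, with the $j$-th in $\ker\beta_j$ and the $i$-th maximizing $\beta_i$ for $i\ne j$. Only one term survives, and we find
$$|\xi|\ge|c_j|\,|\beta_j|^{-1}\prod_{i\ne j}|\beta_i|\ge L^{-C}\tau^2\prod_i|\beta_i|.$$

Condition on the masses to the right of $s+q$. Then $\bigotimes_iZ_i=\mathbf M(m_{s+1})\cdots\mathbf M(m_{s+q})Z'$ for a fixed $Z'$, and $|Z'|\ge c\prod_i|Z_i|$. Lemma 2 applies by Proposition 3(c). So the quotient above has modulus at least $L^{-C}\tau^2$ with probability at least $p_0$. This dominates the error if $A_3$ is large. $\square$

### 5.4 Concluding the Proof of Theorem 2

Let $\mathcal G$ be the set of localized configurations, and let $\mathcal F_s$ be generated by $m_1,\dots,m_s$. Set $M_s=\mathsf P(\mathcal G^c\mid\mathcal F_s)$. By Doob's inequality and Proposition 3(a), the event
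$$\mathcal G'=\{\max_{s\le L}M_s\le p_0/2\}\subset\mathcal G$$
has probability at least $1-CL^{-3}$.

We treat sets of exactly $d$ modes. The proof for fewer modes is the same. Partition $[L^{-1/2},E_+]$ into $O(L^{A_1})$ intervals of length at most $L^{-A_1}/3$. Fix distinct intervals $J_1,\dots,J_d$ of this partition, and fix the integers $\sigma_j$. There are at most $L^C$ such choices.

Let $S$ be the set of $m\in\mathcal G$ that have admissible modes $(E_j,\psi_j)$ with $E_j\in J_j$ and $|\sum_j\sigma_j\sqrt{E_j}|<\eta(L)$. These modes are unique up to sign by Proposition 3(c). For $m\in S$, put $\tau_s(m)=\max_j\|\psi_j1_{[s,L]}\|$. Then
$$\tau_1=1,\qquad\tau_s\ge c\,\tau_{s-1},\qquad\tau_{L-q}\le e^{-c\sqrt L}.\tag{5.5}$$
The second bound follows from the eigenvalue equation. The third follows from (2.1), since the center of an admissible mode is within $C\sqrt L\log L$ of $[1,4L/5]$.

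Let $G$ be a large constant. Set $K=\lceil G\log L\rceil$ and $t_k=L^{-Gk}$, and choose $C_d$ so that $\eta(L)\le t_{K+1}^2$.

For any $m$, let $S_s(m)$ be the set of elements of $S$ that agree with $m$ on $[1,s]$. For $1\le k\le K+1$, let $s_k$ be the first $s\ge1$ at which $S_s(m)$ is empty or contains an element with $\tau_s\le t_k$. These conditions are semialgebraic in $m$, hence measurable. The $s_k$ form a non-decreasing sequence of stopping times, bounded by $L-q$ because of (5.5). The events $\mathcal A_k=\{S_{s_k}(m)\ne\varnothing\}$ decrease with $k$ and contain $S$.

Fix the masses up to $s_k$, in such a way that $\mathcal A_k$ holds. Choose $\bar m\in S_{s_k}$ with $\tau_{s_k}(\bar m)\le t_k$. The minimality of $s_k$ and (5.5) give $\tau_{s_k}(\bar m)\ge ct_k$.

Suppose that a continuation $m$ lies in $\mathcal G\cap\mathcal A_{k+1}$. Then some $\tilde m\in S_{s_{k+1}}(m)$ has $\tau_{s_{k+1}}(\tilde m)\le t_{k+1}$. Lemma 3 selects the same eigenvalues of $m$ whether we start from $\bar m$ or from $\tilde m$. Indeed, for large $G$ the selected eigenvalues lie within $L^{-A_1}/4$ of $J_j$, and Proposition 3(c) applies. So (5.4), applied to $\tilde m$, gives
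$$|F(m)|\le\eta(L)+L^Ct_{k+1}^2.$$
For large $G$, this is smaller than the lower bound of Lemma 4 for $\bar m$. Hence
$$\mathsf P(\mathcal A_{k+1}\mid\mathcal F_{s_k})\le1-p_0+M_{s_k}\qquad\text{on }\mathcal A_k.$$

The events $\mathcal A_k'=\mathcal A_k\cap\{\max_{s\le s_k}M_s\le p_0/2\}$ therefore satisfy $\mathsf P(\mathcal A_{k+1}')\le(1-p_0/2)\mathsf P(\mathcal A_k')$. It follows that
$$\mathsf P(S\cap\mathcal G')\le(1-p_0/2)^K\le L^{-Gp_0/2}.$$
For large $G$, the sum over all choices of $J_j$ and $\sigma_j$ is at most $L^{-3}$. $\square$

## 6. Completing the Proof

### 6.1 Proof of Proposition 2

Let $R\ge0$, and let $\ell$ be an integer with $\max(R_0,8R)\le\ell\le1/\lambda$. Consider an $R$-visible mode of $\Lambda$ with $\nu\ge\ell^{-1/4}$. It satisfies $|\Psi_y|\ge c\lambda\varepsilon$ for some $y$ with $|y-x|\le R+1$. By (2.1), its center is within $C\sqrt\ell\log^2\lambda$ of $y$, hence within $\ell/4$ of $x$. Using (2.1) again, we get
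$$\|\psi1_{\{|y-x|\ge\ell/2\}}\|\le\lambda^{-C}e^{-c\sqrt\ell}\le e^{-c'\sqrt\ell}.\tag{6.1}$$
A tagged mode is $0$-visible. Taking $\ell=R_0$ shows that $\varphi-\hat\varphi$ is negligible.

By (6.1) and Proposition 3(d), each such mode is within $e^{-c\sqrt\ell}$ of a mode of $\Lambda_\ell$, in norm and in frequency. This mode of $\Lambda_\ell$ is admissible. Distinct modes have distinct partners, by orthogonality. Since $x$ is good,
$$\Big|\sum_j\sigma_j\nu_j\Big|\ge\tfrac12\eta(2\ell+1)\tag{6.2}$$
for any non-empty set of at most $d$ such modes and any integers $0<|\sigma_j|\le d$.

Now let $R\ge R_0$, and define
$$\ell_0=8R,\qquad\eta_i=\eta(2\ell_i+1),\qquad\ell_{i+1}=\lceil(4d/\eta_i)^4\rceil,\qquad R^\sharp=\ell_d.$$
Since $\log\ell_{i+1}\le C\log^2\ell_i$, we have $\log R^\sharp\le(\log R)^C$.

Consider a monomial as in the statement. It contains the tagged mode, whose frequency is at least $\ell_0^{-1/4}$, and at most $d-1$ other modes. So for some $0\le i<d$, none of its modes has a frequency in $[\ell_{i+1}^{-1/4},\ell_i^{-1/4})$.

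Collect equal modes in $\omega$. The modes above this range give a non-trivial combination, because the charge is non-zero. By (6.2), its modulus is at least $\eta_i/2$. The modes below the range contribute at most $d\ell_{i+1}^{-1/4}\le\eta_i/4$. Hence $|\omega|\ge\eta_i/4\ge1/R^\sharp$. $\square$

### 6.2 Proof of Proposition 1

By Theorem 2 and Proposition 3(a), a site is good with probability at least $1-C/R_0$. By the ergodic theorem, the good sites almost surely have at least this density. This holds simultaneously for all $\lambda$, since goodness depends only on the integer $R_0$. By the Borel–Cantelli lemma, $[1,N]$ is almost surely localized for all large $N$.

Let $x$ be a good site at distance more than $\sqrt N$ from both ends, and take a tagged mode of $\Lambda$. We follow it through the intervals $\Lambda_\ell$, $\lceil1/\lambda\rceil\le\ell\le\sqrt N$, and finally to $[1,N]$.

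Suppose that its continuation to $\Lambda_\ell$ has $E\ge R_0^{-1/2}/2$ and $|\psi_x|\ge\lambda/2$. Then $E\ge\ell^{-1/2}$. By (2.1), its center is within $C\sqrt\ell\log\ell$ of $x$, and its boundary values are at most $e^{-c\sqrt\ell}$. Extend it by zero to the next interval, which is localized and has length at most $C\ell^2$. Proposition 3(d) gives a mode of that interval within distance $e^{-c\sqrt\ell}$.

The sum $\sum_{\ell\ge1/\lambda}\ell^4e^{-c\sqrt\ell}$ is negligible. So the two assumptions persist, and we end with a mode $k$ of $[1,N]$. The change of $\varphi$ at step $\ell$ is supported within distance $C\ell^2$ of $x$. Hence (3.1) holds with $x_k=x$ and $\hat\varphi_k=\hat\varphi$, and (3.2) is (4.2). Let $\mathcal K$ be the set of all modes obtained in this way, with one choice of $x$ for each.

It remains to count them. As in [11], we sum the weights of the modes over the sites. The weights $m_x\psi_k(x)^2$ of the modes of $\Lambda$ sum to $1$. Those with $|\psi_k(x)|<\lambda$ contribute at most $C\lambda$.

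For the low frequencies, let $f=\sum_{\nu_k<\delta}\psi_k(x)\psi_k$ and $b=f(x)=\|f\|^2$. Then $\sum_y(f(y+1)-f(y))^2\le\delta^2b$, so
$$b^2\le2f(y)^2+2|y-x|\,\delta^2b.$$
Averaging over $|y-x|\le1/\delta$ gives $b\le C\delta$.

The tagged modes thus carry weight at least $1-C\delta$ at $x$. By orthogonality, their continuations are distinct. So $\sum_{k\in\mathcal K}m_x\psi_k(x)^2\ge1-C\delta$. Summing over the good sites $x$ gives $|\mathcal K|\ge(1-C\delta)N$. $\square$

## Appendix A. Localization Estimates

We prove Proposition 3. For Schrödinger operators with singular disorder, localization goes back to [9] and polynomial level spacing to [7]. Here we need bounds that remain polynomial as $E\to0$.

### A.1 Fixed Energy

**Lemma 5.** *There is $\vartheta\in(0,1]$ such that, for $0<E\le E_+$, $j\ge0$ and $|v|=1$,*
$$\mathsf E\,|T_j\cdots T_1v|^{-\vartheta}\le CE^{-1/2}e^{-cEj}.$$

*Proof.* For small $E$ we use Prüfer variables, as in [23]. Let $\mu=\mathsf Em_1$ and $2\cos k=2-E\mu$, so that $k\asymp\sqrt E$. For a solution $u$ of the recursion, write $e^{\mathrm ik}u_{j+1}-u_j=\varrho_je^{\mathrm i\phi_j}$. Then
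$$\varrho_je^{\mathrm i\phi_j}=\varrho_{j-1}e^{\mathrm ik}\big(e^{\mathrm i\phi_{j-1}}-\xi_j\sin\phi_{j-1}\big),\qquad\xi_j=\frac{E(m_j-\mu)}{\sin k}.$$
The $\xi_j$ are centered, of order $k$, and have variance $\sigma^2\asymp k^2$. With $\phi=\phi_{j-1}$, Taylor expansion gives
$$\frac{\varrho_{j-1}}{\varrho_j}=1+\frac{\xi_j}2\sin2\phi+\xi_j^2\Big(\frac38\sin^22\phi-\frac12\sin^2\phi\Big)+O(k^3),$$
$$\phi_j=\phi+k+\xi_j\sin^2\phi+O(k^2).$$
The coefficient of $\xi_j^2$ equals $-1/16+g'(\phi)$ for a trigonometric polynomial $g$. Let $h=1-\sigma^2g/k=1+O(k)$. Averaging over $m_j$, we get
$$\mathsf E\Big[\frac{\varrho_{j-1}}{\varrho_j}h(\phi_j)\,\Big|\,\mathcal F_{j-1}\Big]=h(\phi)-\frac{\sigma^2}{16}+O(k^3)\le(1-cE)\,h(\phi).$$
Iterate this, and use $ck|(u_{j+1},u_j)|\le\varrho_j\le2|(u_{j+1},u_j)|$. The claim follows with $\vartheta=1$ for $E\le E_0$, where $E_0$ is a small constant.

Now let $E\in[E_0,E_+]$. By (5.1), the group generated by the transfer matrices is non-compact and preserves no finite union of lines. Furstenberg's theorem then shows that $j^{-1}\mathsf E\log|T_j\cdots T_1v|$ has a positive limit, uniformly in unit vectors $v$ [6, Part A, Chapters II and III].

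Choose $j$ so that $\mathsf E\log|T_j\cdots T_1v|\ge1$ for all unit $v$. The logarithm is bounded, so $\sup_v\mathsf E|T_j\cdots T_1v|^{-\vartheta}<1$ for small $\vartheta$. This inequality persists near $E$ and can be iterated. A finite covering of $[E_0,E_+]$ finishes the proof, since Jensen's inequality allows us to decrease $\vartheta$. $\square$

### A.2 Proof of Proposition 3

*(a)* We pass from one energy to all energies by comparing two independent sets of bad energies. See [10, 15] for related arguments.

Let $U_y^-=T_y\cdots T_1\binom11$ and $U_y^+=T_{y+1}^{-1}\cdots T_L^{-1}\binom11$, and set $D=L^{10/\vartheta}$. Let $B_x^-$ be the set of $E\in[1/L,E_+]$ such that
$$|U^-_{y'}|\ge D(1+c_0E)^{-|y-y'|}|U_y^-|\qquad\text{for some }0\le y'\le y\le x.$$
Define $B_x^+$ in the same way, with $U^+$ and $x\le y\le y'\le L$. These two random sets are independent.

For small $c_0$, Lemma 5 and Markov's inequality give $\mathsf P(E\in B_x^\pm)\le CL^3D^{-\vartheta}$ for each $E$. The lemma applies to $U^+$ because exchanging the two coordinates conjugates $T^{-1}$ to $T$.

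Each set is defined by $O(L^2)$ polynomial inequalities of degree at most $2L$. So it is a union of $O(L^3)$ closed intervals. If the two sets meet, an endpoint of one of these intervals lies in the other set. By independence,
$$\mathsf P(B_x^-\cap B_x^+\ne\varnothing\text{ for some }x)\le CL^7D^{-\vartheta}=CL^{-3}.$$

Outside this event, let $E\ge1/L$ be an eigenvalue. Its mode $\Psi$ is proportional to both $U^-$ and $U^+$. Let $\mathbf x$ be the largest $x$ with $E\notin B_x^-$, noting that $B_0^-$ is empty. If $\mathbf x<L$, then $E\in B_{\mathbf x+1}^-$, so $E\notin B_{\mathbf x+1}^+$. The step from $\mathbf x$ to $\mathbf x+1$ costs a constant factor. This proves (2.1) with $A=1+10/\vartheta$.

*(b)* Use positively oriented orthonormal frames with first vectors $v_l/|v_l|$. In these frames $M_l$ is upper triangular. Its diagonal entries are $(|v_l|/|v_{l-1}|)^{\pm1}$, and its off-diagonal entry is bounded. The product $M_j\cdots M_{i+1}$ has diagonal entries $(|v_j|/|v_i|)^{\pm1}$, and its off-diagonal entry is at most
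$$C\sum_{l=i+1}^j\frac{|v_j|}{|v_l|}\,\frac{|v_i|}{|v_{l-1}|}\le CLD^2\,\frac{|v_j|}{|v_i|}.$$
This proves the first bound. The identity $v_j'-v_j=\sum_{l\le j}M_j\cdots M_{l+1}(M_l'-M_l)v_{l-1}'$ then gives
$$\max_j\frac{|v_j'-v_j|}{|v_j|}\le CL^2D^2|E'-E|\,\max_j\frac{|v_j'|}{|v_j|},$$
which implies the second.

*(c)* Let $(E,\psi)$ be a mode with $E\ge1/L$. Suppose that another eigenvalue $E'$ satisfies $|E'-E|<L^{-2A-3}$. Apply (b), with $D=L^A$, from each end up to the center of $\psi$. This gives two solutions at energy $E'$, each approximating $\Psi$ on its own side with relative error $O(1/L)$.

Since $E'$ is an eigenvalue, the two solutions are proportional. Comparing them at the center shows that their ratio is $1+O(1/L)$. So an eigenvector for $E'$ lies within $O(1/L)$ of $\psi$, which contradicts orthogonality. We can take $A_1=2A+3$.

*(d)* The operator $-m^{-1}\Delta$ is self-adjoint for $\|\cdot\|$, so it has an eigenvalue $E'$ within $C\tau$ of $E$. In particular, $E'\ge1/L$. By (c), the component of $\phi$ orthogonal to the corresponding mode has norm at most $CL^{A_1}\tau$. $\square$
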